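# Max-Cut and synchronization SDPs in $\tilde\Theta(\varepsilon^{-3/2})$ matrix–vector products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study semidefinite programs whose constraints prescribe diagonal blocks of size at most $K$. These include the Max-Cut SDP ($K=1$) and the strong permutation-synchronization SDP. We compute an exactly feasible $\varepsilon$-optimal solution and a dual certificate with $\tilde O(K\varepsilon^{-3/2})$ matrix–vector products. For Max-Cut on $m$ edges the running time is $\tilde O(m/\varepsilon^{1.5})$. The exponent is $5.5$ for the method of Cai and Lindsey, and the best previous exponent is $3.5$, due to Lee and Padmanabhan. We also prove that $\Omega(K\varepsilon^{-3/2})$ products are necessary.

## 1. Problem and results

Partition $\{1,\dots,n\}$ into blocks of size at most $K$. Write $\mathcal D(M)$ for the block-diagonal part of $M$, $\langle\cdot,\cdot\rangle$ for the Frobenius inner product, and $\|\cdot\|$ for the operator norm. For a nonzero matrix $C\succeq0$, consider

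$$\mathrm{OPT}=\max\{\langle C,X\rangle:\ X\succeq0,\ \mathcal D(X)=I\}.\tag{P}$$

Any block-diagonal $Y\succeq C$ certifies that $\mathrm{OPT}\le\operatorname{Tr}Y$. Indefinite costs and other prescribed blocks reduce to (P); see Corollary 2.

We work in real arithmetic with exact Gaussian samples, and charge $O(K^3)$ for diagonalizing a block. The notation $\tilde O$ hides polylogarithmic factors.

### Previous results

Cai and Lindsey [1] apply non-Euclidean gradient ascent to the dual of the entropically regularized SDP. Their gradient-convergence and rounding theorems solve the Max-Cut SDP in $\tilde O(\varepsilon^{-3})$ iterations, with $\tilde O(\varepsilon^{-2})$ random probes per iteration. Each probe costs $\tilde O(\varepsilon^{-1/2})$ products, provided the dual iterates stay bounded. For blocks of size $K$, both their number of probes and their error grow by a factor $K$.

The best previous nearly-linear-time bound known to me is that of Lee and Padmanabhan [3]. It is for $K=1$ and additive error $\varepsilon\sum_{ij}|C_{ij}|$.

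| Method, $K=1$ | Products, up to logarithms |
|---|---|
| Cai–Lindsey [1] | $\varepsilon^{-5.5}$ |
| Arora–Kale [2] with Chebyshev approximation (see [3]) | $\varepsilon^{-4.5}$ |
| Lee–Padmanabhan [3] | $\varepsilon^{-3.5}$ |
| This paper, upper and lower bound | $\varepsilon^{-1.5}$ |

Jambulapati and Tian [4] also obtain the exponent $3.5$, for general box-spectraplex games. They ask whether lower-rank sketches can save a factor $1/\varepsilon$. Zhao [5] obtains an $O(1/t)$ rate for (P) with $K=1$, using dense matrix operations in every iteration.

### New results

The algorithm takes a block-diagonal $Y_0\succ0$ and a number $R\ge1$ such that

$$Y_0\succeq C,\qquad \operatorname{Tr}Y_0\le R\cdot\mathrm{OPT}.$$

The choice $Y_0=(\operatorname{Tr}C)I$, $R=n$ always works, because $\mathrm{OPT}\ge\operatorname{Tr}C$.

**Theorem 1 (upper bound).** Let $0<\varepsilon\le1/2$ and $\ell_0=\log(nR/\varepsilon)$. The algorithm of Section 2 runs for $O(\ell_0^2/\varepsilon)$ iterations, with $O(K+\ell_0)$ Gaussian probes per iteration. It uses

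$$O\big((K+\ell_0)\,\ell_0^3\,\varepsilon^{-3/2}\big)$$

products with $C$, and $O(nK)$ further operations per product. It outputs a block-diagonal $Y$ and a matrix $V$ with $\tilde O(K/\varepsilon)$ columns and $\mathcal D(VV^\top)=I$. With probability at least $3/4$,

$$Y\succeq C\qquad\text{and}\qquad\langle C,VV^\top\rangle\ge(1-\varepsilon)\operatorname{Tr}Y\ge(1-\varepsilon)\,\mathrm{OPT}.$$

Keeping the best $V$ from $O(\log(1/\delta))$ runs gives a $(1-\varepsilon)$-optimal solution with probability $1-\delta$.

**Corollary 2.** Each of the following holds with probability at least $3/4$.

**(a)** The Max-Cut SDP of a nonnegatively weighted graph with $m$ edges is solved to relative error $\varepsilon$ in time $\tilde O(m\varepsilon^{-3/2})$.

**(b)** For symmetric $A$ with $m\ge n$ nonzero entries, the problem $\max\{\langle A,X\rangle:X\succeq0,\ X_{ii}\le1\}$ of [3] is solved to error $\varepsilon\sum_{ij}|A_{ij}|$ in time $\tilde O(m\varepsilon^{-3/2})$.

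**(c)** Let $A$ be symmetric with a known bound $\|A\|\le L$, $L>0$. Let $B\succ0$ be block-diagonal with $\operatorname{Tr}B=1$. Then $\tilde O(K\varepsilon^{-3/2})$ products with $A$ give an exactly feasible solution of

$$v_\star=\min\{\langle A,X\rangle:\ X\succeq0,\ \mathcal D(X)=B\}$$

with value at most $v_\star+\varepsilon L$.

**(d)** In the setting of (c), let $\beta\ge2/L$ and consider the regularized dual objective of [1],

$$f_\beta(\Lambda)=-\langle B,\Lambda\rangle+\beta^{-1}\log\operatorname{Tr}e^{-\beta(A-\Lambda)}.$$

With $\tilde O(K(\beta L)^{3/2})$ products one obtains a starting point from which the iteration of [1], with step $1/\beta$ and gradient errors at most $\gamma$, satisfies

$$\min_{t<T}\|\nabla f_\beta(\Lambda_t)\|_*\le3\gamma+2\sqrt{(1+\log n)/T}.$$

Here $\|\cdot\|_*$ is the nuclear norm.

Part (c) covers both SDPs for which [1] proves a rounding theorem. It replaces the row-sum norms used there by the spectral norm. It also removes the factors $K$ and $\max_i b_i/\min_i b_i$ from the error. For these SDPs, part (d) removes the term $2\sqrt{\beta\,(\lambda_{\max}(A)-\lambda_{\min}(A))/T}$ from the gradient-convergence theorem of [1].

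**Theorem 3 (lower bound).** There is an absolute constant $c_0$ with the following property. Let $0<\varepsilon\le10^{-4}$, let all blocks have size $K$, and let $n\ge(K/\varepsilon)^{c_0}$. Suppose a randomized algorithm accesses $C$ through at most $q$ adaptive matrix–vector products. Suppose that, for every $C$ with $\frac12I\preceq C\preceq6I$, it outputs with probability at least $1/2$ a feasible $X$ with $\langle C,X\rangle\ge(1-\varepsilon)\mathrm{OPT}$. Then

$$q\ge2\cdot10^{-6}\,K\varepsilon^{-3/2}.$$

Theorem 1 applies to this class with $Y_0=6I$ and $R=12$. It is therefore optimal in both $K$ and $\varepsilon$, up to logarithms.

**Scope.** The lower bound allows outputs of any rank, but the output must be determined by the query answers and the algorithm's randomness. It is not a time lower bound for algorithms that read entries of $C$. I do not treat arbitrary linear constraints, optimal transport, or the weak synchronization SDP of [1].

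### The idea and its sources

With $W=Y^{-1}$, the dual of (P) minimizes $\operatorname{Tr}W^{-1}$ subject to $\lambda_{\max}(CW)\le1$. We replace the constraint by a multiple of $\operatorname{Tr}(CW)^p$, a polynomial analogue of the entropic potential. We then run accelerated dual averaging, keeping $\operatorname{Tr}W^{-1}$ exact.

The dual-averaging iterate is $Z_t=S_t^{-1/2}$, where $S_t$ averages positive semidefinite gradient estimates. Up to a fixed rescaling, each new estimate can only decrease $Z_t$ in the semidefinite order. Along a decreasing direction, the penalty falls at a constant fraction of its linear rate. Overshooting this decrease by a constant factor pays for the sampling error, so the gradient estimates need only constant relative accuracy. The accumulated probes form the primal solution.

Several ingredients come from earlier work:

- The three-sequence scheme and the square-root formulation of (P) are due to Nesterov [6, 7].
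- Paying for large gradients with a descent step follows Allen-Zhu and Orecchia [8].
- Inverse square roots of accumulated matrices appear in AdaGrad [9], and order-reversing gradients are exploited in [10].
- Gaussian probes are used as in [2], and the polynomial approximation is from [11].
- The lower bound starts from the Gaussian conditioning argument used for eigenvector problems in [12].

## 2. The algorithm

Rescale $C$ and $Y_0$ so that $\operatorname{Tr}Y_0=1$. Then $1/R\le\mathrm{OPT}\le1$.

Let $p$ be the least even integer with $p\ge100$ and $p\ge40\ln(nRp)/\varepsilon$. Set

$$\ell=\ln(nRp),\quad \lambda=e^{3\ell/p},\quad \mu=\frac1{nR},\quad \tau=\frac1{20p},\quad a=(1-\tau)^{-1/2},$$

$$k=\max\{25K,\lceil4\ln(1/\tau)\rceil\},\quad T=\lceil2\tau^{-1}\ln(Rp)\rceil,\quad d=\lceil\sqrt{5p\ell}\,\rceil.$$

Then $p=O(\ell_0/\varepsilon)$, $\ell=O(\ell_0)$, and $a\le1+\tau$.

**A polynomial.** Put $s=p/2-1$, and let $J$ be a sum of $s$ independent uniform signs. With $\mathsf T_j$ the Chebyshev polynomials, define

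$$h(x)=\lambda^s\,\mathbb E\big[\mathsf T_{|J|}(x/\lambda)\,\mathbf 1_{|J|\le d}\big].$$

This polynomial has degree at most $d$. Since $\mathbb E\cos(J\vartheta)=\cos^s\vartheta$, we have $\mathbb E\,\mathsf T_{|J|}(y)=y^s$. Hoeffding's inequality gives $\Pr(|J|>d)\le2e^{-d^2/p}\le2e^{-5\ell}$.

On $[0,\lambda]$ it follows that $|h(x)|\le\lambda^s$ and $|h(x)-x^s|\le2\lambda^se^{-5\ell}$. As $4\lambda^pe^{-5\ell}=4e^{-2\ell}\le1/p$,

$$|x^2h(x)^2-x^p|\le\frac1p,\qquad |xh(x)^2-x^{p-1}|\le\frac1p\qquad(0\le x\le\lambda).\tag{1}$$

**Iteration.** Start from $S_0=Y_0^2$ and $W_0=Z_0=Y_0^{-1}$. For $0\le t\le T$ write

$$Q_t=(1-\tau)W_t+\tau Z_t,\qquad M_t=Q_t^{1/2}CQ_t^{1/2}.$$

For $t=0,\dots,T-1$, do the following.

1. Draw a fresh $n\times k$ standard Gaussian matrix $G_t$. Compute
$$F_t=\sqrt{\mu/k}\;Q_t^{1/2}h(M_t)G_t,\qquad H_t=\mathcal D\big((CF_t)(CF_t)^\top\big).$$
2. Set $S_{t+1}=(1-\tau)S_t+\tau H_t$ and $Z_{t+1}=S_{t+1}^{-1/2}$.
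3. Set $\Delta_t=aZ_t-Z_{t+1}$ and $W_{t+1}=Q_t-8\tau\Delta_t$.

The matrices $S_t,Z_t,W_t,Q_t,H_t,\Delta_t$ are all block-diagonal.

**Output.** Let $U$ have $n$ rows and at least $K$ columns. A *block polar factor* of $U$ is a matrix $V$ with

$$\mathcal D(VV^\top)=I,\qquad U=\mathcal D(UU^\top)^{1/2}V.$$

One is obtained from a singular value decomposition of each row block.

For $t\ge1$, let $\mathbf F_t$ be the horizontal concatenation of the matrices $\sqrt{\tau(1-\tau)^{t-1-j}}\,F_j$ over $j<t$. Let $V_t$ be a block polar factor of $C\mathbf F_t$. Output

$$V=V_T,\qquad Y=\lambda Q_T^{-1}.$$

**Cost.** By the Chebyshev recurrence, an iteration uses at most $k(d+1)$ products with $C$ and $O(nKkd)$ other operations. The final polar factor costs $O(nKkT)$. Since $T=O(\ell_0^2/\varepsilon)$, $k=O(K+\ell_0)$ and $d=O(\ell_0/\sqrt\varepsilon)$, these are the costs stated in Theorem 1.

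## 3. Proof of Theorem 1

We use three standard facts.

- **(F1)** On positive definite matrices, $S\mapsto S^{-1/2}$ reverses the semidefinite order, and $\operatorname{Tr}S^{-1}$ is convex and decreasing. On positive semidefinite matrices, $\operatorname{Tr}S^p$ is convex and increasing [13].
- **(F2)** The Lieb–Thirring inequality: $\operatorname{Tr}(AB)^p\le\operatorname{Tr}(A^pB^p)$ for $A,B\succeq0$ and integers $p\ge1$ [13].
- **(F3)** A $K\times k$ standard Gaussian matrix $G$ satisfies $\Pr(\|G\|>\sqrt k+\sqrt K+x)\le e^{-x^2/2}$ for $x\ge0$ [14].

Put

$$\theta=1-16\tau,\qquad \nu=\frac{\mu n}{p}=\frac1{Rp}\le\frac{\mathrm{OPT}}p,\qquad \alpha=\frac{4\ell}p\le\frac\varepsilon{10}.$$

We will use the inequality

$$(1-\tau)\theta/\lambda\ge1-17\tau-3\ell/p\ge1-\alpha.\tag{2}$$

Let $\phi_t=\operatorname{Tr}S_t^{1/2}=\operatorname{Tr}Z_t^{-1}$. Define running averages by $\bar Z_0=Z_0$, $\bar\phi_0=\phi_0=1$ and

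$$\bar Z_{t+1}=(1-\tau)\bar Z_t+\tau Z_{t+1},\qquad \bar\phi_{t+1}=(1-\tau)\bar\phi_t+\tau\phi_{t+1}.$$

### 3.1 Order relations

**Lemma 4.** For every outcome of the probes, the iteration is well defined and

$$0\preceq\Delta_t\preceq aZ_t,\qquad Z_t\preceq2Q_t,\qquad \Delta_t\preceq\tfrac52Q_t,$$

$$0\prec(1-\tau)W_t\preceq Q_t\preceq(1+\tau)W_t,\qquad \theta\operatorname{Tr}W_t^{-1}\le\bar\phi_t.$$

*Proof.* We show by induction that

$$\bar Z_t\succeq\tfrac23Z_t\succ0,\qquad W_t\succeq\theta\bar Z_t+(8-\theta)\tau Z_t.\tag{3}$$

At $t=0$ this holds because $\theta+(8-\theta)\tau=1-9\tau+16\tau^2\le1$.

Assume (3) at time $t$. Then $Q_t\succ0$, so the next step is defined. Since $S_{t+1}\succeq(1-\tau)S_t$, (F1) gives $0\prec Z_{t+1}\preceq aZ_t$. Hence $0\preceq\Delta_t\preceq aZ_t$, and

$$\bar Z_{t+1}\succeq\big[\tfrac23(1-\tau)^{3/2}+\tau\big]Z_{t+1}\succeq\tfrac23Z_{t+1}.$$

Moreover,

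$$\begin{aligned}W_{t+1}&=(1-\tau)W_t+(1-8a)\tau Z_t+8\tau Z_{t+1}\\
&\succeq\theta\bar Z_{t+1}+(8-\theta)\tau Z_{t+1}+\big[(1-\tau)(8-\theta)+1-8a\big]\tau Z_t.\end{aligned}$$

As $a\le1+\tau$, the last bracket is at least $\tau-16\tau^2\ge0$. This proves (3).

Since $\theta\ge3/4$, (3) gives $Z_t\preceq2W_t$. The remaining order relations follow from the definition of $Q_t$ and from $a\le5/4$. Finally, (F1) and (3) give $\theta\operatorname{Tr}W_t^{-1}\le\operatorname{Tr}\bar Z_t^{-1}\le\bar\phi_t$. ∎

Since $W_{t+1}\preceq Q_t$, induction also gives $Z_t,W_t,Q_t\preceq a^tZ_0$. Thus $F_t$ is a uniformly bounded linear image of $G_t$, and all expectations below are finite.

### 3.2 The penalty

For block-diagonal $W\succeq0$ define

$$N(W)=\frac\mu p\operatorname{Tr}\big(C^{1/2}WC^{1/2}\big)^p.$$

This function is convex, increasing, and homogeneous of degree $p$. Its gradient at $Q_t$, within the block-diagonal matrices, is

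$$\Sigma_t=\mu\,\mathcal D\big(Q_t^{-1/2}M_t^pQ_t^{-1/2}\big),\qquad\text{and}\qquad\langle\Sigma_t,Q_t\rangle=pN(Q_t).$$

**Lemma 5.** For every outcome,

$$N(W_{t+1})\le(1-\tau)N(W_t)+\tau\big[\langle\Sigma_t,Z_t-4\Delta_t\rangle-(p-1)N(Q_t)\big].$$

*Proof.* Put $E=8\tau Q_t^{-1/2}\Delta_tQ_t^{-1/2}$. Lemma 4 gives $0\preceq E\preceq I/p$. For $0\le x\le1/p$ we have $(1-x)^p\le1-px/2$. Together with (F2), this yields

$$\begin{aligned}N(W_{t+1})=\frac\mu p\operatorname{Tr}\big(M_t(I-E)\big)^p
&\le\frac\mu p\operatorname{Tr}\big(M_t^p(I-\tfrac p2E)\big)\\
&=N(Q_t)-4\tau\langle\Sigma_t,\Delta_t\rangle.\end{aligned}$$

The tangent to $N$ at $Q_t$ is the affine function $l(W)=\langle\Sigma_t,W\rangle-(p-1)N(Q_t)$. By convexity $l\le N$, so

$$N(Q_t)=(1-\tau)l(W_t)+\tau l(Z_t)\le(1-\tau)N(W_t)+\tau l(Z_t).$$

Combining the two displays proves the lemma. ∎

### 3.3 The sampling error

Let $\mathbb E_t$ denote expectation conditional on $G_0,\dots,G_{t-1}$. Since $CQ_t^{1/2}=Q_t^{-1/2}M_t$,

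$$\tilde\Sigma_t:=\mathbb E_tH_t=\mu\,\mathcal D\big(Q_t^{-1/2}M_t^2h(M_t)^2Q_t^{-1/2}\big).$$

The next lemma shows that the correlation between $H_t$ and $Z_{t+1}$ costs no more than the descent gained in Lemma 5.

**Lemma 6.** $\ \mathbb E_t\langle H_t,Z_{t+1}\rangle\ge\mathbb E_t\langle\tilde\Sigma_t,Z_t-4\Delta_t\rangle$.

*Proof.* Fix one block. Write $H,\tilde\Sigma,Z,\Delta$ for the corresponding blocks of $H_t,\tilde\Sigma_t,Z_t,\Delta_t$.

The corresponding row block of $CF_t$ has the form $k^{-1/2}PG_t$, where $P$ is determined by the past and $PP^\top=\tilde\Sigma$. Write $P=\tilde\Sigma^{1/2}O$, where $O$ has orthonormal rows. Then

$$H\preceq\omega\tilde\Sigma,\qquad\omega=\|OG_t\|^2/k,$$

and $OG_t$ is conditionally a standard Gaussian matrix with at most $K$ rows.

Let $\zeta=(\|OG_t\|-\sqrt k-\sqrt K)_+$. Since $k\ge25K$, we have $\omega\le(1.2+\zeta/\sqrt k)^2\le3+2\zeta^2/k$. By (F3),

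$$\mathbb E_t(\omega-4)_+\le\frac2k\int_{k/2}^\infty e^{-x/2}\,dx=\frac4ke^{-k/4}\le\frac\tau2.$$

Because $0\preceq\Delta\preceq aZ$, every outcome satisfies

$$\langle H,\Delta\rangle\le\omega\langle\tilde\Sigma,\Delta\rangle\le4\langle\tilde\Sigma,\Delta\rangle+(\omega-4)_+\,a\langle\tilde\Sigma,Z\rangle.$$

The matrix $Z$ is determined by the past. Therefore

$$\mathbb E_t\langle H,aZ-\Delta\rangle\ge a(1-\tau/2)\langle\tilde\Sigma,Z\rangle-4\,\mathbb E_t\langle\tilde\Sigma,\Delta\rangle.$$

Use $a(1-\tau/2)\ge1$ and sum over the blocks. ∎

### 3.4 A contracting gap

Let $c_0'=0$ and $c_t'=\langle C,\mathbf F_t\mathbf F_t^\top\rangle$ for $t\ge1$. Then $c_{t+1}'=(1-\tau)c_t'+\tau\langle C,F_tF_t^\top\rangle$. Define

$$\Psi_t=2\phi_t-c_t',\qquad \Phi_t=\bar\phi_t+N(W_t)-\Psi_t.$$

Since $Y_0\succeq C$, we have $N(W_0)\le\nu$, and so $\Phi_0\le0$. The next lemma shows that $\Phi_t$ acts as a duality gap.

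**Lemma 7.** For every outcome:

1. $\Psi_t\le\langle C,V_tV_t^\top\rangle+2(1-\tau)^{t/2}$ for $t\ge1$, and $\Psi_t\le\mathrm{OPT}+2(1-\tau)^{t/2}$ for $t\ge0$.
2. $\bar\phi_t+N(W_t)\ge(1-\alpha)\mathrm{OPT}$.

*Proof.* For part 1, the case $t=0$ holds because $\Psi_0=2$. For $t\ge1$ put $U=C\mathbf F_t$, so that $S_t=(1-\tau)^tY_0^2+\mathcal D(UU^\top)$.

Apply the triangle inequality for the nuclear norm to each row block of the concatenation $[(1-\tau)^{t/2}Y_0,\ U]$. This gives

$$\phi_t\le(1-\tau)^{t/2}+\operatorname{Tr}\mathcal D(UU^\top)^{1/2}=(1-\tau)^{t/2}+\langle V_t,C\mathbf F_t\rangle.$$

Expanding $\|C^{1/2}(V_t-\mathbf F_t)\|_F^2\ge0$ gives $2\langle V_t,C\mathbf F_t\rangle-c_t'\le\langle C,V_tV_t^\top\rangle\le\mathrm{OPT}$. Part 1 follows.

For part 2, first suppose $\lambda_{\max}(CW_t)\le\lambda$. Then $\lambda W_t^{-1}\succeq C$, so Lemma 4 and (2) give

$$\bar\phi_t\ge\theta\operatorname{Tr}W_t^{-1}\ge\theta\,\mathrm{OPT}/\lambda\ge(1-\alpha)\mathrm{OPT}.$$

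Otherwise $N(W_t)\ge\mu\lambda^p/p=e^{2\ell}\ge\mathrm{OPT}$. ∎

**Lemma 8.** On the event $M_t\preceq\lambda I$,

$$\mathbb E_t\Phi_{t+1}\le(1-\tau)\Phi_t+14\tau\nu.$$

*Proof.* For $S,Z\succ0$,

$$\langle S,Z\rangle+\operatorname{Tr}Z^{-1}-2\operatorname{Tr}S^{1/2}=\|Z^{1/2}S^{1/2}-Z^{-1/2}\|_F^2\ge0,$$

with equality at $Z=S^{-1/2}$. Hence

$$\begin{aligned}2\phi_{t+1}&=\langle S_{t+1},Z_{t+1}\rangle+\operatorname{Tr}Z_{t+1}^{-1}\\
&\ge2(1-\tau)\phi_t+\tau\phi_{t+1}+\tau\langle H_t,Z_{t+1}\rangle.\end{aligned}$$

Insert this and Lemma 5 into the definition of $\Phi_{t+1}$. The terms $\tau\phi_{t+1}$ cancel. Taking $\mathbb E_t$ and applying Lemma 6, we obtain

$$\frac{\mathbb E_t\Phi_{t+1}-(1-\tau)\Phi_t}{\tau}\le\mathbb E_t\langle\Sigma_t-\tilde\Sigma_t,Z_t-4\Delta_t\rangle+\Big[\mathbb E_t\langle C,F_tF_t^\top\rangle-(p-1)N(Q_t)\Big].$$

By (1), $\pm(\Sigma_t-\tilde\Sigma_t)\preceq(\mu/p)Q_t^{-1}$. Also $0\preceq Z_t\preceq2Q_t$ and $0\preceq4\Delta_t\preceq10Q_t$. So the first term is at most $12\nu$.

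For the bracket, use (1) and Young's inequality $x^{p-1}\le\frac{p-1}px^p+\frac1p$:

$$\mathbb E_t\langle C,F_tF_t^\top\rangle=\mu\operatorname{Tr}\big(M_th(M_t)^2\big)\le\mu\operatorname{Tr}M_t^{p-1}+\nu\le(p-1)N(Q_t)+2\nu.$$

The bracket is therefore at most $2\nu$. ∎

### 3.5 Conclusion

Let $\sigma$ be the first $t\in\{0,\dots,T\}$ with $M_t\not\preceq\lambda I$, and let $\sigma=\infty$ if there is none. The event $\{\sigma>t\}$ is determined by $G_0,\dots,G_{t-1}$.

**The spectrum stays in range.** By Lemma 7, $\Psi_t\le3$, so $\Phi_t+3\ge N(W_t)\ge0$. On $\{\sigma>t\}$, Lemma 8 then gives $\mathbb E_t\Phi_{t+1}\le\Phi_t+4\tau$. Hence

$$\mathbb E\big[\Phi_{\min(\sigma,T)}+3\big]\le3+4\tau T\le4+8\ell.$$

If $\sigma\le T$, Lemma 4 gives

$$N(W_\sigma)\ge(1+\tau)^{-p}N(Q_\sigma)\ge\frac{\mu\lambda^p}{2p}=\frac{e^{2\ell}}2.$$

By Markov's inequality and $\ell\ge\ln100$,

$$\Pr(\sigma\le T)\le(8+16\ell)e^{-2\ell}\le0.01.\tag{4}$$

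**The gap becomes small.** Put $m_t=\alpha\,\mathrm{OPT}+2(1-\tau)^{t/2}$. Lemma 7 gives $\Phi_t+m_t\ge0$ for every outcome. Let

$$g_t=\mathbb E\big[(\Phi_t+m_t)\mathbf 1_{\sigma>t}\big].$$

Nonnegativity, Lemma 8, and $m_{t+1}\ge(1-\tau)m_t$ give

$$g_{t+1}\le\mathbb E\big[(\Phi_{t+1}+m_{t+1})\mathbf 1_{\sigma>t}\big]\le(1-\tau)(g_t-m_t)+m_{t+1}+14\tau\nu.$$

Since $g_0\le m_0$, induction yields $g_T\le m_T+14\nu$. The choice of $T$ gives $(1-\tau)^{T/2}\le\nu$. Using $\ell\ge4$,

$$g_T\le\alpha\,\mathrm{OPT}+16\nu\le2\alpha\,\mathrm{OPT}.$$

By Markov's inequality and (4), with probability at least $0.79$ we have both $\sigma>T$ and $\Phi_T+m_T\le10\alpha\,\mathrm{OPT}$.

On this event $M_T\preceq\lambda I$. So $Y=\lambda Q_T^{-1}\succeq C$, and $\mathrm{OPT}\le\operatorname{Tr}Y$. By (2) and Lemmas 4 and 7,

$$(1-\alpha)\operatorname{Tr}Y\le\theta\operatorname{Tr}W_T^{-1}\le\bar\phi_T\le\Psi_T+\Phi_T\le\langle C,VV^\top\rangle+9\alpha\,\mathrm{OPT}.$$

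Therefore $\langle C,VV^\top\rangle\ge(1-10\alpha)\operatorname{Tr}Y\ge(1-\varepsilon)\operatorname{Tr}Y$. This proves Theorem 1. ∎

## 4. Proof of Corollary 2

**(a)** Delete isolated vertices and let $C$ be the graph Laplacian. Take $Y_0=2\mathcal D(C)$ and $R=2$.

**(b)** Delete zero rows and columns. After adding a coordinate, every vector of norm at most one is the average of two unit vectors. The problem is therefore equivalent to the unit-diagonal problem with cost

$$A'=\frac14\begin{pmatrix}A&A\\A&A\end{pmatrix}.$$

Let $D$ be the diagonal matrix of absolute row sums of $A'$. Then $-D\preceq A'\preceq D$ and $\operatorname{Tr}D=\sum_{ij}|A_{ij}|$. Apply Theorem 1 with $C=A'+2D$, $Y_0=3D$, $R=3$ and accuracy $\varepsilon/3$.

**(c)** Put $C=B^{1/2}(2LI-A)B^{1/2}$, so that $LB\preceq C\preceq3LB$. Apply Theorem 1 with $Y_0=3LB$, $R=3$ and accuracy $\varepsilon/6$. On success, $\operatorname{Tr}Y\le6L$. Set

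$$X=B^{1/2}VV^\top B^{1/2},\qquad\Lambda_0=2LI-B^{-1/2}YB^{-1/2}.$$

Then $\mathcal D(X)=B$ and $\Lambda_0\preceq A$, so $\langle B,\Lambda_0\rangle\le v_\star\le\langle A,X\rangle$. The two outer terms differ by $\operatorname{Tr}Y-\langle C,VV^\top\rangle\le\varepsilon L$.

**(d)** Take $\varepsilon=1/(\beta L)$ in (c). Since $\Lambda_0\preceq A$ and $\langle B,\Lambda_0\rangle\ge v_\star-1/\beta$,

$$f_\beta(\Lambda_0)\le-v_\star+(1+\log n)/\beta.$$

For every block-diagonal $\Lambda$ we have $f_\beta(\Lambda)\ge-\langle B,\Lambda\rangle+\lambda_{\max}(\Lambda-A)\ge-v_\star$. The last step follows by testing $\Lambda-A$ against a primal optimizer.

The proof of the gradient-convergence theorem in [1, Appendix D] shows that every step, from any point, satisfies

$$\|\hat g_t\|_*^2\le4\beta\,[f_\beta(\Lambda_t)-f_\beta(\Lambda_{t+1})]+4\gamma^2,$$

where $\hat g_t$ is the gradient estimate. Sum over $t<T$ and use $\|\nabla f_\beta(\Lambda_t)\|_*\le\|\hat g_t\|_*+\gamma$. ∎

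## 5. Proof of Theorem 3

The notation here is independent of Sections 2–4. We show that a near-optimal output found with $q$ queries puts constant weight on $O(q\sqrt\varepsilon)$ Gaussian directions. We then show that feasibility requires $\Omega(K/\varepsilon)$ such directions.

Suppose for contradiction that $q<2\cdot10^{-6}K\varepsilon^{-3/2}$. The right side is at least $2$, so we may assume $q\ge1$. Call an event *likely* if it has probability at least $0.99$ once $c_0$ is a sufficiently large absolute constant. We will use fewer than ten likely events.

Let $W$ be a GOE matrix. That is, $W$ is symmetric with independent centered Gaussian entries, of variance $1/n$ above the diagonal and $2/n$ on it. The input is $C=3I+W$. Querying $C$ is equivalent to querying $W$.

### Step 1. The optimal value

By eigenvalue rigidity [15], with probability tending to one, every eigenvalue of $W$ is within $n^{-1/2}$ of the corresponding quantile of the semicircle law on $[-2,2]$.

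Put $r=\lceil\sqrt n\rceil$. The quantile of the $r$-th largest eigenvalue is $2-O(n^{-1/3})$. So it is likely that $\|W\|\le5/2$ and that the top $r$ eigenvalues are at least $2-\varepsilon/2$. In that case $\frac12I\preceq C\preceq6I$.

Let $F$ be $\sqrt{n/r}$ times the matrix of the top $r$ orthonormal eigenvectors. By rotation invariance, $(r/n)FF^\top$ is a uniformly random rank-$r$ projection. Such a projection has mean $(r/n)I$, and each entry has variance at most $2r/n^2$. Indeed, its diagonal entries are $\mathrm{Beta}(r/2,(n-r)/2)$, and its off-diagonal entries are identically distributed with squares summing to at most $r$.

Let $F'$ be a block polar factor of $F$. Since $|\sqrt x-1|\le|x-1|$,

$$\mathbb E\|F-F'\|_F^2\le\mathbb E\|\mathcal D(FF^\top)-I\|_F^2\le2nK/r.$$

Also $|\langle W,FF^\top-F'F'^\top\rangle|\le2\sqrt n\,\|W\|\,\|F-F'\|_F$. It is therefore likely that $\mathrm{OPT}\ge(5-\varepsilon)n$. A successful output then satisfies

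$$\langle W,X/n\rangle\ge(1-\varepsilon)(5-\varepsilon)-3\ge2-6\varepsilon.\tag{5}$$

### Step 2. What the queries reveal

Fix a random seed for which the algorithm succeeds with probability at least $0.49$ over $W$. We may assume that its output is always feasible. By Gram–Schmidt and padding, we may also assume that it makes exactly $q$ orthonormal queries $v_1,\dots,v_q$. Put

$$Q=[v_1,\dots,v_q],\qquad P_j=I-\sum_{l\le j}v_lv_l^\top.$$

Given the first $j$ answers, $P_jWP_j$ has the law of $P_jW'P_j$, where $W'$ is an independent GOE matrix. To see this by induction, condition on the first $j-1$ answers, which determine $v_j$. By rotation invariance and independence of the entries, the three objects

$$v_j^\top Wv_j\sim\mathcal N(0,2/n),\qquad P_jWv_j\sim\mathcal N(0,P_j/n),\qquad P_jWP_j$$

are conditionally independent, and the third has the claimed law. The $j$-th answer reveals only the first two.

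Take independent auxiliary vectors $\xi_j\sim\mathcal N(0,I/n)$ and set

$$\gamma_j=P_jWv_j+2^{-1/2}(v_j^\top Wv_j)v_j+(I-P_{j-1})\xi_j.$$

Given the past, $\gamma_j\sim\mathcal N(0,I/n)$. So $\Gamma=[\gamma_1,\dots,\gamma_q]$ has independent $\mathcal N(0,1/n)$ entries.

Write $Q^\top\Gamma=N+E$, with $N$ strictly lower triangular and $E$ upper triangular. For $l\le j$, the entry $E_{lj}=\langle v_l,\gamma_j\rangle$ is $\mathcal N(0,1/n)$.

The $j$-th column of $\Gamma-QE$ is $P_jWv_j$, and $v_j^\top Wv_j=\sqrt2E_{jj}$. Summing $P_{j-1}WP_{j-1}-P_jWP_j$ over $j$ gives

$$W=\Gamma Q^\top+Q\Gamma^\top+Q\big(\sqrt2\operatorname{Diag}E-E-E^\top\big)Q^\top+P_qWP_q.\tag{6}$$

The output $X$ is determined by the answers, and $\|X/n\|_F\le1$. Hence

$$\mathbb E\|E\|_F^2\le\frac{q^2}n,\qquad\mathbb E\|\Gamma^\top\Gamma-I\|_F^2=\frac{q(q+1)}n,\qquad\mathbb E\langle P_qWP_q,X/n\rangle^2\le\frac2n.$$

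So it is likely that each of $\|E\|_F$, $\|\Gamma^\top\Gamma-I\|$ and $|\langle P_qWP_q,X/n\rangle|$ is at most $\varepsilon$.

Fix an outcome on which the algorithm succeeds and all the likely events hold, including the one in Step 4. Write $X/n=VV^\top$ and put $A=Q^\top V$. Then $\|V\|_F=1$ and $\|A\|_F\le1$.

The third term of (6) has operator norm at most $4\varepsilon$. So (5) and (6) give $2\langle\Gamma A,V\rangle\ge2-11\varepsilon$. It follows that

$$0\le\|\Gamma A-V\|_F^2\le(1+\varepsilon)\|A\|_F^2-1+11\varepsilon.$$

Therefore

$$\|\Gamma A-V\|_F^2\le12\varepsilon,\qquad\|A\|_F^2\ge1-12\varepsilon.\tag{7}$$

### Step 3. Few directions carry half the weight

Put $s=\sqrt\varepsilon$. We have $\|N\|\le\|\Gamma\|+\|E\|\le1+s$. By (7),

$$\|(N-I)A\|_F=\|Q^\top(\Gamma A-V)-EA\|_F\le4s.$$

Thus $B=(1+2s)I-N$ satisfies $\|BA\|_F\le6s$ and $B+B^\top\succeq2sI$.

The matrix $B$ is triangular with diagonal entries $1+2s$, so $\operatorname{Tr}B^{-1}\le q$. Consequently

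$$2q\ge2\operatorname{Tr}B^{-1}=\operatorname{Tr}\big(B^{-1}(B+B^\top)B^{-\top}\big)\ge2s\|B^{-1}\|_F^2.$$

Let $\Pi$ be the spectral projection of $B^\top B$ onto the eigenvalues at most $144s^2$, and let $d$ be its rank. Then $d\le144s^2\|B^{-1}\|_F^2$, and $\|(I-\Pi)A\|_F^2\le\|BA\|_F^2/(144s^2)\le1/4$. With (7), this gives

$$d\le144\,q\sqrt\varepsilon,\qquad\|\Pi A\|_F^2\ge\tfrac12.\tag{8}$$

### Step 4. Feasibility requires many directions

Let $G_1,\dots,G_{n/K}$ be the row blocks of $\sqrt n\,\Gamma$. They are independent $K\times q$ standard Gaussian matrices. Define the block-diagonal test matrix

$$\Theta=\bigoplus_i\big(G_i\Pi G_i^\top-dI_K\big).$$

We claim it is likely that, simultaneously for all orthogonal projections $\Pi$ on $\mathbb R^q$, with $d=\operatorname{rank}\Pi$,

$$\begin{aligned}\tfrac1n\operatorname{Tr}\Theta&\approx0,&\Gamma^\top\Theta\Gamma&\approx(K+1)\Pi,\\
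\tfrac1n\operatorname{Tr}\Theta^2&\approx d(K+1),\quad&\Gamma^\top\Theta^2\Gamma&\approx d(K+1)I+(K^2+3K+4)\Pi.\end{aligned}\tag{9}$$

Here $\approx$ means equality up to $1/4$ in absolute value or operator norm.

For a fixed $\Pi$, the right sides of (9) are the expectations of the left sides. To check this, rotate $\Pi$ to a coordinate projection. A block of $\Theta$ is then $\sum_{j\le d}(g_jg_j^\top-I)$, where the $g_j$ are the columns of $G_i$. The off-diagonal expectations in (9) vanish by sign symmetry. The others follow from these identities for $g\sim\mathcal N(0,I_K)$:

$$\mathbb E(gg^\top-I)^2=(K+1)I,\qquad\mathbb E(|g|^4-|g|^2)=K(K+1),$$

$$\mathbb E\,|g|^2(|g|^2-1)^2=K(K^2+4K+5).$$

For uniformity in $\Pi$, note that each entry on the left of (9) is an average over $i$ of a polynomial of degree at most six in the entries of $G_i$. Its coefficients are bounded by a fixed polynomial in $K$ and $q$, uniformly in $\Pi$.

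There are at most $(Kq+1)^6$ monomials of degree at most six. The empirical average of each has variance $O(K/n)$. Chebyshev's inequality and a union bound over these monomials give (9) for all $\Pi$ at once, when $n$ exceeds a fixed polynomial in $K$ and $q$. This proves the claim.

Now apply (9) to the projection from Step 3. Feasibility gives $\mathcal D(VV^\top)=I/n$, so

$$\operatorname{Tr}(V^\top\Theta V)=\tfrac1n\operatorname{Tr}\Theta,\qquad\|\Theta V\|_F^2=\tfrac1n\operatorname{Tr}\Theta^2.$$

By (8) and (9),

$$\big\langle\Theta(\Gamma A+V),\,\Gamma A-V\big\rangle=\operatorname{Tr}(A^\top\Gamma^\top\Theta\Gamma A)-\tfrac1n\operatorname{Tr}\Theta\ge\frac{K+1}2-\frac12=\frac K2.$$

Again by (9), both $\|\Theta\Gamma A\|_F^2$ and $\|\Theta V\|_F^2$ are at most $9K(d+K)$. The Cauchy–Schwarz inequality and (7) give

$$\frac K2\le6\sqrt{K(d+K)}\,\sqrt{12\varepsilon},\qquad\text{that is,}\qquad K\le1728\,\varepsilon\,(d+K).$$

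Since $\varepsilon\le10^{-4}$, this implies $d\ge K/(3456\,\varepsilon)$. By (8),

$$q\ge\frac{K\varepsilon^{-3/2}}{144\cdot3456}>2\cdot10^{-6}K\varepsilon^{-3/2}.$$

This contradiction proves Theorem 3. ∎
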